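\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Non-realizability of finite index subgroups]{On the non-realizability of finite index subgroups of braid groups and mapping class groups by homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
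We prove that for $n\ge 4$ no finite index subgroup of the braid group $B_n$ can be realized by homeomorphisms of the disk with $n$ marked points. The bound on $n$ is sharp. More generally, the mapping class group of a surface of genus $g$ with $n$ marked points and $b$ boundary components has a realizable subgroup of finite index if and only if $3g-3+n+b\le 1$. We also prove that the Torelli group of a closed surface of genus $g$ is realizable by homeomorphisms if and only if $g\le 2$.
\end{abstract}
\maketitle

\section{introduction}

Write $S=S_{g;n}^b$ for a compact connected oriented surface of genus $g$ with $n$ interior marked points and $b$ boundary components. The group $\Homeo_+(S)$ consists of the orientation-preserving homeomorphisms that permute the marked points and are the identity on the boundary, and $\Mod(S)=\pi_0(\Homeo_+(S))$. We call a subgroup of $\Mod(S)$ \emph{realizable} if the projection
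\[
pr_{g;n}^b:\Homeo_+(S_{g;n}^b)\to \Mod(S_{g;n}^b)
\]
has a section over it. Our main result is the following.

\begin{thm}\label{main}
The group $\Mod(S_{g;n}^b)$ has a realizable subgroup of finite index if and only if $3g-3+n+b\le 1$. When $3g-3+n+b\ge 2$, no subgroup containing a nonzero power of every Dehn twist is realizable.
\end{thm}

Let $B_n=\Mod(S_{0;n}^1)$ be the braid group and let $\Mod(S_{0;n,1})<\Mod(S_{0;n+1})$ be the stabilizer of one marked point. Chen \cite[Theorem 1.1]{Chen} showed that $B_n$, $\Mod(S_{0;n,1})$ and $\Mod(S_{0;n})$ are not realizable for $n\ge 6$. We obtain the exact range, and we obtain it for all subgroups of finite index.

\begin{cor}\label{braid}
The groups $B_n$ and $\Mod(S_{0;n,1})$ are realizable for $n\le 3$ and have no realizable finite index subgroup for $n\ge 4$. The group $\Mod(S_{0;n})$ is realizable for $n\le 4$ and has no realizable finite index subgroup for $n\ge 5$.
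\end{cor}

In particular the pure braid group on $n\ge4$ strands is not realizable. This settles Questions 3.10, 3.11 and 3.12 of Mann--Tshishiku \cite{MT}. For closed surfaces, Theorem \ref{main} answers Farb's question on sections over finite index subgroups \cite[Question 6.6]{Farb}.

The method also applies to subgroups of infinite index. Let $\mathcal H_g<\Mod(S_g)$ be the centralizer of a hyper-elliptic involution, and let $\mathcal I_g<\Mod(S_g)$ be the Torelli group.

\begin{thm}\label{torelli}
No finite index subgroup of $\mathcal H_g$ is realizable for $g\ge 2$. No finite index subgroup of $\mathcal H_g\cap\mathcal I_g$ is realizable for $g\ge 3$. The Torelli group $\mathcal I_g$ is realizable if and only if $g\le 2$.
\end{thm}

\para{Historic remark}
Morita \cite{Mor} proved that in large genus $\Mod(S_g)$ does not lift to the group of $C^2$ diffeomorphisms, and his cohomological argument covers finite index subgroups. Results in class $C^1$ are due to Franks--Handel \cite{FH}, Bestvina--Church--Souto \cite{BCS} and, for braid groups, Salter--Tshishiku \cite{ST}. For homeomorphisms, the non-realizability of $\Mod(S_g)$, $g\ge2$, is due to Markovic \cite{Mar} and Markovic--Saric \cite{MS}. Simpler proofs were found by Le Calvez \cite{LC}, Chen \cite{Chen} and Chen--Salter \cite{CS}. These proofs rely on torsion, in the group or in a subquotient, and do not pass to finite index subgroups.

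The closest results to ours assume that the action preserves area. Under that assumption Chen--Markovic \cite{CM} ruled out $\mathcal I_g$ for $g\ge 6$, and Chen \cite{ChenPure} ruled out the pure braid group for $n\ge 9$. In the other direction, Thurston realized $B_3$; see \cite[Section 4]{MT}.

\para{Idea of the proof}
We work in the compactified universal cover, a closed disk. To a lift $\ell$ of a simple closed curve we attach the set $K(\ell)$ of points that the realized twist drags to an end of $\ell$. These sets can be very wild, but they are nested like half-planes. The curves crossing $\ell$ then assign a real number, the slope, to every point in a minimal set of the twist. Twists commuting with the given one act on slopes without a common fixed point. We use them to build a path that follows $\ell$ and avoids the corner formed by the half-planes of two other curves. For three suitable curves, two such paths must cross, and at a crossing point the conditions they satisfy are contradictory.

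\para{Connection with the work of Markovic and Chen}
We do not use the minimal decomposition theory of \cite{Mar}, but three of our steps adapt ideas from that line of work. Lemma \ref{stable} controls a twist by means of a commuting pseudo-Anosov map. This is the method of \cite{Mar,CM}, and it is a form of global shadowing \cite{Han}. Lemma \ref{connect} is a substitute for the fact that a homeomorphism preserves each element of its minimal decomposition; compare also \cite{LC}. Building an essential connected set from sets preserved by elements of a centralizer is an idea of \cite{CM,ChenPure}. The new ingredients are the slope function and the crossing argument. They take the place of both torsion and the Poincar\'e--Birkhoff theorem.

\para{Structure of the paper}
Section 2 studies the dynamics of commuting twists. Section 3 deduces the results above from a technical statement, Theorem \ref{key}, which is proved in Section 4.

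\section{a local argument}

\subsection{Twist systems and lines}
Let $X=S_{g;n}$ be a closed surface with $3g-3+n\ge 2$. Give $X$ a hyperbolic metric in which each marked point is a cone point of angle $2\pi/3$. Then $X$ is the quotient of the Poincar\'e disk $\DD$ by a cocompact Fuchsian group, the \emph{deck group}. A \emph{curve} in $X$ is a simple closed curve that avoids the marked points and does not bound a disk with at most one marked point. We identify a curve with its geodesic representative.

\begin{defn}[Twist system]
A \emph{twist system} on a set $\CC$ of curves is a family $h_c\in\Homeo_+(X)$, $c\in\CC$, with the following properties.
\begin{itemize}
\item[(T1)] The mapping class of $h_c$ is a positive even power of the Dehn twist $T_c$.
\item[(T2)] If $c$ and $d$ are disjoint, then $h_c$ and $h_d$ commute.
\item[(T3)] Each $h_d$ permutes the isotopy classes in $\CC$. If it sends $c$ to $c'$, then some positive power of $h_dh_ch_d^{-1}$ is a positive power of $h_{c'}$.
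\end{itemize}
\end{defn}

Fix a twist system. Every element of $\Homeo_+(X)$ lifts to $\DD$. Each lift is a quasi-isometry and extends to a homeomorphism of the closed disk $\cD$. An isotopy does not change the extension on $\partial\DD$.

A \emph{piece} of $c\in \CC$ is a component of the complement of the preimage of $c$ in $\DD$. The limit set $\Lambda_Y\subset\partial \DD$ of a piece $Y$ is a Cantor set. Comparing $h_c$ with a twist supported in an annulus gives two facts.
\begin{itemize}
\item There is a unique lift $t_Y$ of $h_c$ that fixes $\Lambda_Y$ point-wise.
\item If pieces $Y$ and $A$ are adjacent along a geodesic, then $t_At_Y^{-1}$ is a nontrivial deck translation along that geodesic.
\end{itemize}
By uniqueness, if $F$ is a lift of a homeomorphism commuting with $h_c$ and $F(\Lambda_Y)=\Lambda_Y$, then $F$ commutes with $t_Y$. In particular $t_Y$ commutes with the deck transformations preserving $Y$.

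\begin{defn}[Lines]
A \emph{line} is a geodesic $\ell\subset \DD$ covering a curve $c\in\CC$, together with a choice of an adjacent piece $Y_\ell$ of $c$. We require that the image of $Y_\ell$ in $X$ be filled by two intersecting curves of $\CC$. We write $t_\ell=t_{Y_\ell}$.
\end{defn}

Let $N_\eps(\ell)\subset\cD$ be the open Euclidean $\eps$-neighborhood of the two endpoints of $\ell$, and put
\[
D_\eps(\ell)=\bigcup_{i\in\ZZ}t_\ell^i(N_\eps(\ell)),\qquad K(\ell)=\bigcap_{\eps>0}D_\eps(\ell).
\]
The set $D_\eps(\ell)$ is open in $\cD$. The set $K(\ell)$ consists of the points whose $t_\ell$-orbit closure contains an endpoint of $\ell$. Since $t_\ell$ fixes these endpoints, $K(\ell)$ is unchanged if $t_\ell$ is replaced by a nonzero power.

Let $F$ be a deck transformation or a lift of some $h_d^{\pm1}$. It acts on lines through its action on $\partial\DD$. By (T3) and uniqueness of lifts, $Ft_\ell F^{-1}$ and $t_{F\ell}$ have positive powers in common. Therefore
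\begin{equation}\label{equiv}
F(K(\ell))=K(F\ell).
\end{equation}
We also note that for lines $\ell$ and $m$,
\begin{equation}\label{comm}
m\subset Y_\ell\quad\Longrightarrow\quad t_\ell t_m=t_mt_\ell .
\end{equation}
Indeed, the two underlying curves are distinct and disjoint, so by (T2) the commutator is a deck transformation. It fixes the infinite limit set of $Y_\ell\cap Y_m$ point-wise, so it is trivial.

\subsection{Invariant neighborhoods}

\begin{lem}\label{stable}
Let $\ell,m$ be lines with $m\subset Y_\ell$. Each endpoint of $m$ has arbitrarily small connected open $t_\ell$-invariant neighborhoods $U\subset\cD$ such that $U\cap\DD$ is simply connected.
\end{lem}

\begin{proof}
Write $t=t_\ell$ and $Y=Y_\ell$. Choose $a,b\in\CC$ filling the image of $Y$. By Thurston's construction \cite{Thu}, the class of $h_ah_b^{-1}$ is pseudo-Anosov on that subsurface. Let $F$ be a lift of $h_ah_b^{-1}$ preserving $\Lambda_Y$. It commutes with $t$.

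Pass to a finite cover of $X$ without cone points, replace $F$ by a power, and lift one of the two invariant laminations. This gives a measured geodesic lamination in $Y$ with the following properties. It has no atoms, it crosses $m$, and it is invariant under the deck transformations preserving $Y$. Moreover the action of $F$ on endpoints permutes the leaves and multiplies the measure of every set of leaves by some $\lambda>1$. For $p,q\in\DD$, let $d(p,q)$ be the measure of the set of leaves separating $p$ from $q$. This is a pseudo-metric.

Since $F$ and $t$ are quasi-isometries, there is $R$ such that each of them maps every half-plane into the $R$-neighborhood of the half-plane with the corresponding ideal boundary. By cocompactness, there is $C$ such that the leaves meeting any ball of radius $R$ have measure at most $C$. If a leaf separates $p$ from $q$, its image leaf separates $Fp$ from $Fq$ unless it passes within distance $R$ of one of these two points. Since $t$ fixes the endpoints of every leaf, a leaf separating $p$ from $tp$ passes within distance $R$ of $tp$. Hence
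\[
d(Fp,Fq)\ge\lambda\, d(p,q)-2C,\qquad d(p,tp)\le C.
\]
The second inequality shows that $M_i=\sup_p d(p,t^ip)$ is finite. The first, together with $Ft^i=t^iF$, gives $M_i\ge\lambda M_i-2C$. Thus $M_i\le M:=2C/(\lambda-1)$ for all $i\in\ZZ$.

Let $e,e'$ be the endpoints of $m$. The geodesic $m$ is periodic and crosses the lamination, so the leaves crossing some compact segment of $m$ have measure greater than $M$. These leaves form a compact family. They therefore all separate a connected open neighborhood $N$ of $e$ from a connected open neighborhood $N'$ of $e'$. It follows that $t^i(N)\cap N'=\emptyset$ for every $i$.

Both $e$ and $e'$ are fixed by $t$. So $O=\bigcup_i t^i(N)$ is connected, open and invariant, and the component $Z$ of $\cD-O$ containing $N'$ is invariant. The set $U=\cD-Z$ is a connected open invariant neighborhood of $e$ that misses $N'$. Since $Z$ is connected and meets $\partial\DD$, the set $U\cap\DD$ is simply connected. Finally, deck translations along $m$ commute with $t$, and they carry $U$ into arbitrarily small neighborhoods of $e$.
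\end{proof}

\subsection{Nesting and connectedness}
We need three relations between lines $\ell$ and $m$.
\begin{itemize}
\item They \emph{face each other} if $m\subset Y_\ell$ and $\ell\subset Y_m$.
\item They are \emph{opposite} if they cover the same curve $c$ and one of the following holds. Either they are the same geodesic with different chosen pieces, or they are distinct boundary geodesics of a piece of $c$ other than $Y_\ell$ and $Y_m$.
\item They are \emph{separated} if $D_\eps(\ell)\cap D_\eps(m)=\emptyset$ for some $\eps>0$, and hence for all smaller $\eps$.
\end{itemize}

\begin{lem}\label{face}
Lines that face each other are separated.
\end{lem}

\begin{proof}
Let $\ell,m$ face each other. They have no common endpoint. By Lemma \ref{stable} there are disjoint open sets $U\supset N_\eps(\ell)$ and $V\supset N_\eps(m)$, for some $\eps$, with $U$ invariant under $t_m$ and $V$ invariant under $t_\ell$. If $t_\ell^iz\in U$ and $t_m^jz\in V$, then $t_\ell^it_m^jz\in U\cap V$ by \eqref{comm}. This is impossible.
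\end{proof}

\begin{lem}\label{opp}
If $\ell$ and $m$ are opposite, then $K(\ell)\cup K(m)=\cD$.
\end{lem}

\begin{proof}
Let $A\ne Y_\ell$ be the other piece adjacent to $\ell$. Then $t_A=\gamma t_\ell$, where $\gamma$ is a nontrivial translation along $\ell$ commuting with $t_\ell$. If $z\notin K(\ell)$, its $t_\ell$-orbit stays away from the endpoints of $\ell$. So $t_A^iz=\gamma^it_\ell^iz$ converges to an endpoint of $\ell$ as $i\to+\infty$.

If $m$ is the same geodesic as $\ell$, then $t_m=t_A$, and so $z\in K(m)$. Otherwise $m$ is another boundary geodesic of $A$. If $z\notin K(m)$, the same argument shows that $t_A^iz$ converges to an endpoint of $m$. But $\ell$ and $m$ have no common endpoint.
\end{proof}

The next lemma uses the following standard facts about the prime ends of a bounded simply connected plane domain; see \cite[Chapter 2]{Pom}. Adding the prime ends gives a closed disk. A homeomorphism of the domain that extends to a homeomorphism of its closure also extends to this disk. An arc in the domain that lands at a boundary point converges to a prime end. If two such arcs converge to the same prime end, they land at the same point, and they can be joined in the domain within any neighborhood of that point.

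\begin{lem}\label{connect}
Let $k,\ell,m$ be lines with $\ell,m\subset Y_k$. For every $\eps>0$ there is $\delta>0$ such that the $t_k$-orbit of each point of $D_\delta(\ell)\cap D_\delta(m)$ lies in a single component of $D_\eps(\ell)\cap D_\eps(m)$.
\end{lem}

\begin{proof}
Put $s=t_k$. For each endpoint $e$ of $\ell$ or $m$, choose two $s$-invariant neighborhoods $V_e,U_e$ as in Lemma \ref{stable}, with $\overline{V_e}\subset U_e$ and with $U_e$ inside the $\eps$-neighborhood of $e$. Choose $\delta$ so that each $V_e$ contains the $\delta$-neighborhood of $e$.

Let $w\in D_\delta(\ell)\cap D_\delta(m)$. Then $w\in t_\ell^i(V_e)\cap t_m^j(V_{e'})$ for some $i,j$ and some endpoints $e$ of $\ell$ and $e'$ of $m$. Set
\[
H=t_\ell^i(U_e)\subset D_\eps(\ell),\qquad H'=t_m^j(U_{e'})\subset D_\eps(m).
\]
By \eqref{comm}, these connected open sets are $s$-invariant, and the $s$-orbit of $w$ has compact closure in $H\cap H'$. So the orbit meets only finitely many components of $H\cap H'$, and the component $E$ containing $w$ is periodic under $s$. It suffices to show that its least period $q$ is $1$. Note that a connected open subset of $\cD$ meets $\DD$ in a connected dense subset.

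If $H'\cap\DD\subset H$, then $H\cap H'$ is connected and we are done. Otherwise follow an arc in $H'\cap\DD$ from a point of $E$ until it first leaves $H$. This gives a half-open arc $\beta\subset E\cap\DD$ landing at a point $p\in H'-H$. Let $\omega$ be the corresponding prime end of $H\cap\DD$. The map $s$ acts on the circle of prime ends preserving orientation. It has a fixed point there, because $H$ is a neighborhood of the fixed point $e\in\partial\DD$.

If $s\omega=\omega$, then $\beta$ and $s\beta$ are joined in $H$ within the neighborhood $H'$ of $p$. Hence $sE=E$. If $s\omega\ne\omega$, then the orbit of $\omega$ is strictly monotone in the complement of a fixed prime end. Suppose that $q\ge2$. Then $\omega,s\omega,s^q\omega,s^{q+1}\omega$ are distinct and occur in this cyclic order. The first and third are joined by a path in $E\cap\DD$, and the second and fourth by a path in $sE\cap\DD$. These paths meet, so $sE=E$, a contradiction.
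\end{proof}

\section{general case}

\subsection{Charts}
A chart records how a family of curves crosses a given line.

\begin{defn}[Chart]\label{chart}
Let $\ell$ be a line of a twist system, with endpoints $\ell^-$ and $\ell^+$. A \emph{chart along $\ell$} consists of a dense set $Q\subset\RR$ and lines $m^-(x,y)$, $m^+(x,y)$ indexed by $(x,y)\in Q\times\ZZ$, subject to (C1)--(C4) below. We abbreviate
\[
K^\pm(x,y)=K(m^\pm(x,y)),\qquad D^\pm_\eps(x,y)=D_\eps(m^\pm(x,y)).
\]
We say that $F$ \emph{acts by} a bijection $\phi$ of $Q\times\ZZ$ if $Fm^\pm(x,y)=m^\pm(\phi(x,y))$ for all $x,y$.
\begin{itemize}
\item[(C1)] The lines $m^-(x,y)$ and $m^+(x,y)$ are opposite, and $\ell^\pm\in K^\pm(x,y)$.
\item[(C2)] If $x<x'$ and $y'-y$ is sufficiently large in terms of $x$ and $x'$, then $m^-(x,y)$ and $m^+(x',y')$ are separated.
\item[(C3)] The map $t_\ell$ acts by $(x,y)\mapsto(x,y+N)$ for some $N\neq0$. Some deck translation $\tau$ along $\ell$ towards $\ell^+$ acts by $(x,y)\mapsto(x+2,y+2)$.
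\item[(C4)] For each $u\in Q$ there is a line $k(u)$ such that $Y_{k(u)}$ contains $\ell$ and all the lines $m^\pm(u,y)$. The map $t_{k(u)}$ acts by $(x,y)\mapsto(\sigma_u(x),y)$, where $\sigma_u$ is an increasing homeomorphism of $\RR$ with fixed set $u+\ZZ$.
\end{itemize}
\end{defn}

The following technical theorem is proved in Section 4.

\begin{thm}\label{key}
Suppose that $\ell$ has a chart. Let $x<x'$ be in $Q$ and let $y,y'\in\ZZ$. For all sufficiently small $\eps>0$, there is a path from $\ell^-$ to $\ell^+$ that lies in $D_\eps(\ell)$ and is disjoint from $D^-_\eps(x,y)\cap D^+_\eps(x',y')$.
\end{thm}

We use it to prove the next statement, from which all our results follow.

\begin{thm}\label{nosystem}
There is no twist system on $\CC$ in any of the following cases.
\begin{itemize}
\item[(a)] $X=S_{g;n}$ with $2g+n\ge5$, and $\CC$ is the set of all curves.
\item[(b)] $X=S_{1;2}$ or $X=S_g$ with $g\ge2$, and $\CC$ is the set of curves invariant under a hyper-elliptic involution $\iota$. For $S_{1;2}$, the involution exchanges the marked points.
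\item[(c)] $X=S_g$ with $g\ge3$, and $\CC$ is the set of separating curves invariant under a hyper-elliptic involution $\iota$.
\end{itemize}
\end{thm}

For the braid groups only case (a) is needed. In the next two subsections we assume that a twist system exists.

\subsection{Charts from a five-holed sphere}
In case (a), put $\OO=X$. In cases (b) and (c), choose the metric to be $\iota$-invariant and let $\OO$ be the orbifold $X/\iota$. We choose a compact subsurface $P\subset\OO$ without cone points that is a sphere with five boundary circles. We call these circles the \emph{holes} $1,\dots,5$. No hole will bound a disk free of cone points.
\begin{itemize}
\item[(a)] Cutting $X$ along $g$ curves and removing disks around the marked points gives a sphere with $2g+n\ge5$ boundary circles. Take an essential five-holed sphere inside it.
\item[(b)] Each of the holes $1,2,3,4$ bounds a disk with one cone point, of order $2$. Hole $5$ bounds a disk with the remaining cone points.
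\item[(c)] The holes $1,\dots,5$ bound disks with $1,2,2,2$ and $2g-5$ cone points respectively.
\end{itemize}

A simple arc in $P$ from hole $i$ to hole $j\ne i$ determines a \emph{curve of type $(i,j)$}, the frontier in $P$ of a regular neighborhood of the arc and the two holes. This neighborhood is the \emph{small side} of the curve, and the rest of $P$ is its \emph{large side}. Call the curve \emph{good} if each of its lifts to $\DD$, straightened to a geodesic and equipped with the piece on the large side, is a line.

In cases (a) and (b) all curves of these types are good. In case (c), the curves of types $(1,j)$ and $(j,5)$ with $j\in\{2,3,4\}$ are good. To check this in case (b), note that the preimage of the curve in $X$ is either two parallel copies of an invariant nonseparating curve, or an invariant separating curve with a one-holed torus on the large side. In case (c), the curves listed have an odd number of cone points on each side, at least three on the small side and at least five on the large side. So in every case we get a curve of $\CC$, and the relevant component of its complement contains another curve of $\CC$. That curve and its image under a high power of a pseudo-Anosov map fill the component. In (b) and (c) we take the pseudo-Anosov map to commute with $\iota$.

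Since the exponents in (T1) are even, the homeomorphism attached to a good curve is isotopic to a lift of a positive power of the Dehn twist about that curve in $\OO$.

We will draw topological curves in place of geodesics. Suppose that two curves in $\OO$ meet in two points and bound no bigon free of cone points. Then their preimages in a finite manifold cover bound no bigon, and so are in minimal position \cite[Proposition 1.7]{FM}. Thus two of their lifts to $\DD$ cross at most once, and lifts that cross have linked endpoints. This applies to all the crossing pairs below.

\medskip
Let $c$ be a curve of type $(1,2)$, and let $\ell$ be an oriented lift of $c$, regarded as a line. We construct a chart along $\ell$. By symmetry, the construction also applies to the types $(1,3)$ and $(1,4)$.

Identify the large side of $c$ with the pillowcase $(\RR^2/\ZZ^2)/\pm1$ with its four corners blown up to circles. Then $c$ is the circle of slopes $\RR P^1\cong\RR/\ZZ$, and $\ell$ is its universal cover $\RR$, with the coordinate increasing towards $\ell^+$. Let $\widetilde Q\subset\RR$ be the preimage of the rational slopes. We allow the ends of arcs to slide along boundary circles. Each simple arc in the large side from $c$ to a hole is then isotopic to a straight segment of rational slope. So $\widetilde Q$ indexes the lifts of these arcs that start on $\ell$. The \emph{type} of $x\in\widetilde Q$ is the hole $3$, $4$ or $5$ at which the segment ends. Each type is dense in $\RR$.

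Call $x<x'$ \emph{adjacent} if $x'<x+1$ and the two slopes are Farey neighbors. In that case the two segments are disjoint and have different types. Their Farey mediant lies between $x$ and $x'$, is adjacent to both, and has the third type. Any two elements of $\widetilde Q$ are joined by a finite increasing chain of adjacent elements.

The small side of $c$ contains a unique class of simple arcs from $c$ to hole $1$, and a unique class from $c$ to hole $2$. Index their lifts starting on $\ell$, in order, by $y\in\frac12\ZZ$, so that the integers correspond to hole $1$.

For $(x,y)\in\widetilde Q\times\frac12\ZZ$, join the lifted arcs $x$ and $y$ by a straight segment across a collar $\RR\times[0,1]$ of $\ell$. The resulting arc $\alpha(x,y)$ projects to a simple arc between two holes, which determines a curve $a(x,y)$. The small side of $a(x,y)$ meets $c$ in one segment. The oriented line $\ell$ crosses the lift of this small side that contains $\alpha(x,y)$. Let $m^+(x,y)$ be the lift of $a(x,y)$ through which $\ell$ \emph{enters}, and let $m^-(x,y)$ be the lift through which $\ell$ \emph{leaves}.

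\begin{lem}\label{exists}
Let $Q\subset \widetilde Q$ be the set of elements of type $3$ or $4$. The lines $m^\pm(x,y)$ with $(x,y)\in Q\times\ZZ$ form a chart along $\ell$.
\end{lem}

\begin{proof}
The corresponding curves $a(x,y)$ have type $(1,3)$ or $(1,4)$, so they are good.

(C1) Whenever $a(x,y)$ is good, the lines $m^\pm(x,y)$ are opposite. They are the same geodesic when $a(x,y)$ bounds a disk with exactly two cone points, both of order $2$, and otherwise they are distinct boundary geodesics of one piece. Put $m=m^-(x,y)$. The point $\ell^+$ lies in the open arc of $\partial\DD$ on the $Y_m$ side of $m$. The map $t_m$ has fixed points in this arc arbitrarily near both of its ends. Hence $\ell^+\notin K^-(x,y)$, and Lemma \ref{opp} gives $\ell^+\in K^+(x,y)$. In the same way $\ell^-\in K^-(x,y)$.

(C3) Represent $t_\ell$ by a twist supported in the collar. It fixes the lifted arcs $x$ and shifts the lifted arcs $y$ by a nonzero integer. For $\tau$, take the translation corresponding to going twice around $c$. It belongs to the deck group of $X$, since $X\to\OO$ has degree at most two.

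(C4) Let $d$ be the essential non-peripheral curve in the large side of $c$ that is disjoint from the segment of slope $u$. It has type $(4,5)$ or $(3,5)$, so it is good. Its large side contains $c$ and every $a(u,y)$. Let $k(u)$ be a lift of $d$ bounding the lift of this large side that contains $\ell$. Then $Y_{k(u)}$ contains $\ell$, and it contains the lines $m^\pm(u,y)$ because they cross $\ell$. The twist about $d$ is the identity on the small side of $c$ and on the collar. It acts on slopes as a parabolic element of $\mathrm{PSL}_2(\ZZ)$ fixing the slope $u$. So $t_{k(u)}$ acts by $(x,y)\mapsto(\sigma_u(x),y)$, where $\sigma_u$ is the lift of a nontrivial parabolic with $\sigma_u(u)=u$. The fixed set of $\sigma_u$ is $u+\ZZ$.

(C2) Let $x<x'$ be in $Q$. We claim that for every sufficiently large $r$ there is a chain of adjacent elements
\[
x=x_0<x_1<\dots<x_r=x'
\]
of $\widetilde Q$ in which type $5$ occurs only at odd indices. Start with any chain. After inserting a mediant if necessary, type $5$ occurs in it. A mediant inserted next to an element of type $5$ does not have type $5$. Working from left to right, insert a mediant just before each element of type $5$ whose index is even. Then insert mediants repeatedly just after the last element of type $5$ until the length is $r$. This proves the claim.

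Take $r=2(y'-y)$ and put $p_i=(x_i,y+i/2)$, so that $p_0=(x,y)$ and $p_r=(x',y')$. In both coordinates, $p_{i+1}$ lies strictly between $p_i$ and $p_i+(1,1)$. Hence the projections of $\alpha(p_i)$ and $\alpha(p_{i+1})$ are disjoint, and they end at four different holes. So the small sides of $a(p_i)$ and $a(p_{i+1})$ are disjoint.

No curve $a(p_i)$ has type $(1,5)$. Thus all of them are good, except for those of type $(2,j)$, $j\in\{3,4\}$, in case (c). Such a curve bounds a disk with four cone points, and we replace it as follows. Prolong its arc to one of the two cone points behind hole $j$. Take a regular neighborhood of the prolonged arc together with the disk behind hole $2$. This is a smaller disk, with three cone points, and it meets $c$ in the same segment as before. Use it as the small side. Its boundary is a good curve, and we define $m^\pm(p_i)$ with this curve.

Now $m^+(p_i)$ and $m^-(p_i)$ are opposite lines for every $i$. The lifts of the small sides of $a(p_i)$ and $a(p_{i+1})$ alternate along $\ell$. After leaving through $m^-(p_i)$, the line $\ell$ meets no lift of either curve until it enters through $m^+(p_{i+1})$. So these two lines face each other. By Lemmas \ref{face} and \ref{opp}, for small $\eps$ and $0\le i<r$ we have
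\[
D^+_\eps(p_{i+1})\subset\cD-D^-_\eps(p_i)\subset K^+(p_i)\subset D^+_\eps(p_i).
\]
Therefore $D^+_\eps(p_r)\subset D^+_\eps(p_1)$, and the latter set is disjoint from $D^-_\eps(p_0)$.
\end{proof}

\subsection{The proof of Theorem \ref{nosystem}}

\begin{proof}
Choose three disjoint arcs in $P$ from hole $1$ to the holes $2$, $3$ and $4$. Travel along a lift of hole $1$ to $\DD$, and let $\beta_i$, $i\in\ZZ$, be the successive lifts of the three arcs that start on it. If hole $1$ surrounds a single cone point, this sequence is periodic, with period at least $6$.

The projection of $\beta_i$ determines a curve of type $(1,2)$, $(1,3)$ or $(1,4)$. Let $L_i$ be the oriented lift of this curve that comes in alongside $\beta_i$, follows the lifted hole across $\beta_{i+1}$ and $\beta_{i+2}$, and goes out alongside $\beta_{i+3}$. The lines $L_{i-3}$ and $L_i$ run along the two sides of $\beta_i$, and they are opposite. The lines $L_i$ and $L_{i+1}$ cross, so their endpoints are linked.

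Consider the chart along $L_i$ given by Lemma \ref{exists}. The arcs $\beta_{i+1}$ and $\beta_{i+2}$ cross $L_i$ in this order. Their projections are disjoint, start at hole $1$, and do not end at hole $5$. So up to isotopy they are $\alpha(x,y)$ and $\alpha(x',y)$ for some $x<x'$ in $Q$ and $y\in\ZZ$. The line $L_i$ leaves the lifted small side around $\beta_{i+1}$ through $L_{i+1}$. It enters the one around $\beta_{i+2}$ through $L_{i-1}$. In other words,
\[
m^-(x,y)=L_{i+1},\qquad m^+(x',y)=L_{i-1}.
\]

Apply Theorem \ref{key} to $L_0$ and to $L_1$, with the same small $\eps$. We obtain paths $\gamma_0$ and $\gamma_1$ in $\cD$, joining the endpoints of $L_0$ and of $L_1$ respectively, such that
\begin{align*}
\gamma_0&\subset D_\eps(L_0)-\big(D_\eps(L_1)\cap D_\eps(L_{-1})\big),\\
\gamma_1&\subset D_\eps(L_1)-\big(D_\eps(L_2)\cap D_\eps(L_0)\big).
\end{align*}
Their endpoints are linked, so they have a common point $z$. This point lies in $D_\eps(L_0)\cap D_\eps(L_1)$. Hence it lies in neither $D_\eps(L_{-1})$ nor $D_\eps(L_2)$. But $L_{-1}$ and $L_2$ are opposite, and this contradicts Lemma \ref{opp}.
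\end{proof}

\subsection{The proof of Theorem \ref{main}}

\begin{proof}
Let $S=S_{g;n}^b$ with $3g-3+n+b\ge2$. Suppose that $\Gamma<\Mod(S)$ contains a nonzero power of every Dehn twist, as every finite index subgroup does, and that $\mathcal E$ is a section over $\Gamma$. Collapse each boundary component to a marked point to obtain $X=S_{g;n+b}$. Homeomorphisms of $S$ descend to $X$, and each curve $c$ in $X$ determines an isotopy class in $S$.

Choose an even $N_c>0$ with $T_c^{N_c}\in\Gamma$, and let $h_c$ be the homeomorphism of $X$ induced by $\mathcal E(T_c^{N_c})$. Twists about disjoint curves commute, and $fT_cf^{-1}=T_{f(c)}$ for $f\in\Mod(S)$. So the $h_c$ form a twist system on the set of all curves. If $2g+n+b\ge5$, this contradicts Theorem \ref{nosystem}(a). The remaining possibilities are $X=S_{1;2}$ and $X=S_2$. There, restricting to the $\iota$-invariant curves contradicts Theorem \ref{nosystem}(b).

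Now let $3g-3+n+b\le1$. Let $Z<\Mod(S)$ be the central subgroup generated by the boundary twists. It is free abelian with a basis consisting of boundary twists. The quotient $\Mod(S)/Z$ embeds in the mapping class group of a sphere with at most four marked points or of a torus with at most one. So it has a free, possibly trivial, subgroup $F$ of finite index \cite[Chapters 2 and 3]{FM}. The preimage of $F$ in $\Mod(S)$ splits as $F\times Z$. Realize $Z$ by twists supported in disjoint boundary collars, and realize a free basis of $F$ by homeomorphisms that are the identity on these collars. This is a section over $F\times Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{braid}]
The negative statements follow from Theorem \ref{main}, since $\Mod(S_{0;n,1})$ has finite index in $\Mod(S_{0;n+1})$. The positive statements are known. The group $B_n$ is trivial or infinite cyclic for $n\le2$, and $B_3$ was realized by Thurston \cite[Section 4]{MT}. The group $\Mod(S_{0;n})$ is realized by rotations for $n\le3$, and by affine maps of the pillowcase for $n=4$ \cite[Section 2.2.5]{FM}. Restriction gives the case of $\Mod(S_{0;n,1})$ for $n\le3$.
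\end{proof}

\subsection{Application to the hyper-elliptic and Torelli groups}

\begin{proof}[Proof of Theorem \ref{torelli}]
The twist about an $\iota$-invariant curve lies in $\mathcal H_g$. It also lies in $\mathcal I_g$ if the curve is separating. As in the proof of Theorem \ref{main}, a section over a finite index subgroup of $\mathcal H_g$, or of $\mathcal H_g\cap \mathcal I_g$, gives a twist system. This contradicts case (b), respectively case (c), of Theorem \ref{nosystem}. It follows that $\mathcal I_g$ is not realizable for $g\ge3$. The group $\mathcal I_g$ is trivial for $g\le1$, and $\mathcal I_2$ is free by Mess \cite{Mess}, so these groups are realizable.
\end{proof}

\section{the proof of theorem \ref{key}}

This section uses only Section 2 and Definition \ref{chart}. Fix a chart along $\ell$, and put $t=t_\ell$ and $B=\cD-\{\ell^-,\ell^+\}$. By (C1) and Lemma \ref{opp},
\begin{equation}\label{cover}
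K^-(x,y)\cup K^+(x,y)=\cD .
\end{equation}
By (C2), the set $K^-(x,y)$ is disjoint from some $D^+_\eps(x',y')$, which is a neighborhood of $\ell^+$ by (C1). The symmetric statement holds for $K^+(x,y)$. Together with \eqref{cover}, this gives
\begin{equation}\label{ends}
K^\pm(x,y)\text{ contains a neighborhood of }\ell^\pm\text{ and misses a neighborhood of }\ell^\mp.
\end{equation}

Let $\mathcal R$ be the union of the compact minimal sets of $t$ contained in $B$. A point of $\mathcal R$ returns to each of its neighborhoods at a set of times that is unbounded above and below. The maps $t$, $\tau$ and $t_{k(u)}$ commute with $t$ and fix $\ell^\pm$, so they preserve $\mathcal R$.

\begin{lem}[Slope]\label{slope}
For each $z\in\mathcal R$ there is a unique $\xi(z)\in\RR$ such that, for all $(x,y)\in Q\times \ZZ$,
\[
x<\xi(z)\ \Longrightarrow\ z\in K^+(x,y)-K^-(x,y),\qquad
x>\xi(z)\ \Longrightarrow\ z\in K^-(x,y)-K^+(x,y).
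\]
We have $\xi(tz)=\xi(z)$, $\xi(\tau z)=\xi(z)+2$ and $\xi(t_{k(u)}z)=\sigma_u(\xi(z))$. If $\xi(z_i)\to\pm\infty$, then $z_i\to\ell^\pm$.
\end{lem}

\begin{proof}
Let $Q^\pm$ be the set of $x\in Q$ such that $z\in K^\pm(x,y)$ for some $y$. These two sets cover $Q$ by \eqref{cover}. Both are nonempty, by \eqref{ends}, \eqref{equiv} and (C3), because $\tau^iz\to\ell^\pm$ as $i\to\pm\infty$.

We claim that no element of $Q^-$ is smaller than an element of $Q^+$. Suppose that $z\in K^-(x,y)\cap K^+(x',y')$ with $x<x'$. Choose $u\in Q$ with $x<u<x'$. By (C2), for a very negative $v$ the set $K^-(u,v)$ misses some $D_\eps^+(x',y')$, which is a neighborhood of $z$. Thus $K^+(u,v)$ contains a neighborhood of $z$. By recurrence, \eqref{equiv} and (C3),
\[
z\in t^i(K^+(u,v))=K^+(u,v+iN)
\]
for a set of integers $i$ that is unbounded above and below. When $v+iN$ is large, (C2) says that this set is disjoint from $K^-(x,y)$. This contradiction proves the claim.

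Since $Q$ is dense, $\sup Q^+=\inf Q^-$. By \eqref{cover} this number has the property required of $\xi(z)$, and no other number does. The three formulas follow from uniqueness, \eqref{equiv}, (C3) and (C4).

Finally, fix $x\in Q$. If $\xi(z)>x+2i$, then $z\in\tau^i(K^+(x,0))$. By \eqref{ends} these sets shrink to $\ell^+$ as $i\to+\infty$. The argument for $\ell^-$ is the same.
\end{proof}

A point of $\mathcal R$ is not in $K(\ell)$. The next lemma finds one that is nevertheless approximated by points whose orbits come arbitrarily close to the ends of $\ell$.

\begin{lem}\label{point}
There is $z\in\mathcal R$ that lies in the closure of $D_\eps(\ell)$ for every $\eps>0$.
\end{lem}

\begin{proof}
Let $\pi:B\to\ell$ be the orthogonal projection, a continuous proper map. For $L>0$, let $W_L\subset B$ be the set of points whose $t$-orbit has projection of hyperbolic diameter greater than $L$. This set is open and invariant under $t$ and $\tau$. It is not all of $B$, since $t$ fixes the limit set of $Y_\ell$. It is nonempty, since $t$ acts as a nontrivial translation along $\ell$ on the limit set of the other piece adjacent to $\ell$.

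As $B$ is connected, the frontier of $W_L$ in $B$ is nonempty. It is closed in $B$, invariant, and disjoint from $W_L$, so its orbits have compact closure in $B$. It therefore contains a point $z_L\in\mathcal R$. After applying a power of $\tau$, we may assume that $0\le\xi(z_L)\le2$.

Fix $x<0$ and $x'>2$ in $Q$. By Lemma \ref{slope}, the whole $t$-orbit of each $z_L$ lies in
\[
C=\overline{K^+(x,0)\cap K^-(x',0)}.
\]
By \eqref{ends}, $C$ is a compact subset of $B$. Let $z_\infty$ be an accumulation point of $z_L$ as $L\to\infty$. Its $t$-orbit also lies in $C$.

Fix a compact neighborhood $C'$ of $C$ in $B$. Given $\eps>0$, we have $W_L\cap C'\subset D_\eps(\ell)$ for all large $L$, because $\pi(\cD-N_\eps(\ell))$ is bounded. So $z_L\in\overline{D_\eps(\ell)}$ for all large $L$, and hence $z_\infty\in\overline{D_\eps(\ell)}$. The sets $\overline{D_\eps(\ell)}$ are closed and $t$-invariant. We can therefore take for $z$ any point of a minimal subset of the orbit closure of $z_\infty$.
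\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Choose $u_1,u_2\in Q$ strictly between $x$ and $x'$, with $u_1-u_2\notin\ZZ$. Take a large integer $v$, and for $i=1,2$ put
\[
m_i^+=m^+(u_i,v),\qquad m_i^-=m^-(u_i,-v),\qquad s_i=t_{k(u_i)},\qquad \sigma_i=\sigma_{u_i}.
\]
By (C2), each $m_i^+$ is separated from $m^-(x,y)$, and each $m_i^-$ is separated from $m^+(x',y')$. Hence for all sufficiently small $\eps$ the open set
\[
\Omega=D_\eps(\ell)\cap\bigcup_{i=1,2}\big(D_\eps(m_i^+)\cup D_\eps(m_i^-)\big)
\]
is disjoint from $D^-_\eps(x,y)\cap D^+_\eps(x',y')$. Fix such an $\eps$. By (C1), $\Omega$ contains $\ell^-$ and $\ell^+$. Let $\Omega^-$ and $\Omega^+$ be the components containing them. Components of $\Omega$ are open and path connected, so it suffices to prove that $\Omega^-=\Omega^+$.

Let $z$ be given by Lemma \ref{point}. The increasing homeomorphisms $\sigma_1$ and $\sigma_2$ have no common fixed point. So the orbit of $\xi(z)$ under the group they generate is unbounded above and below. Choose a finite sequence $\xi_0,\dots,\xi_r$ in this orbit, with $\xi_0$ very negative and $\xi_r$ very positive, such that
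\[
\xi_{j+1}=\sigma_{i(j)}^{e(j)}(\xi_j)\neq\xi_j,\qquad i(j)\in\{1,2\},\quad e(j)=\pm1 .
\]
Choose $g_0\in\langle s_1,s_2\rangle$ with $\xi(g_0z)=\xi_0$, and set $g_{j+1}=s_{i(j)}^{e(j)}g_j$. By Lemma \ref{slope} we have $\xi(g_jz)=\xi_j$, and we can arrange that $g_0z\in\Omega^-$ and $g_rz\in\Omega^+$.

For $j<r$, the number $\xi_j$ is moved by $\sigma_{i(j)}$, so $\xi_j\ne u_{i(j)}$. By Lemma \ref{slope}, one of the two lines $m_{i(j)}^\pm$, which we call $n_j$, satisfies $g_jz\in K(n_j)$. By (C4), Lemma \ref{connect} applies to the lines $k(u_{i(j)})$, $\ell$ and $n_j$. Choose $\delta>0$ that works in that lemma for our $\eps$ and for all $j<r$.

Each $g_j$ commutes with $t$ and fixes $\ell^\pm$. So there is $\delta'>0$ such that $g_j(D_{\delta'}(\ell))\subset D_\delta(\ell)$ for all $j\le r$. By the choice of $z$, there are points $w\in D_{\delta'}(\ell)$ arbitrarily close to $z$. The sets $\Omega^\pm$ and $D_\delta(n_j)$ are open. So we can choose such a point $w$ with
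\[
g_0w\in\Omega^-,\qquad g_rw\in\Omega^+,\qquad g_jw\in D_\delta(\ell)\cap D_\delta(n_j)\quad(0\le j<r).
\]
By Lemma \ref{connect}, the points $g_jw$ and $g_{j+1}w=s_{i(j)}^{e(j)}(g_jw)$ lie in one component of $D_\eps(\ell)\cap D_\eps(n_j)$, and this set is contained in $\Omega$. Thus $g_0w,\dots,g_rw$ lie in one component of $\Omega$, and $\Omega^-=\Omega^+$.
\end{proof}

\end{document}
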